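\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Uniform controllability of gas dynamics]{Global exact controllability of isentropic gas dynamics, uniformly in the vanishing viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional isentropic Euler system with an artificial viscosity $\eps$, controlled at both ends of an interval. We show that every bounded initial state, of any size and possibly containing vacuum, can be steered exactly to any constant state of positive density and to any moving viscous shock. The controls are bounded independently of $\eps$, and the control time depends neither on $\eps$ nor on the initial state. Letting $\eps\to0$ gives a global exact controllability result for bounded entropy solutions. We also prove uniform exact controllability to steady viscous shocks for nonlinear scalar laws with analytic flux. The proof combines a relative energy estimate, whose weight is built from a second entropy of the solution, with a sidewise Cauchy problem in a Gevrey class.
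\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Shock profiles for isentropic gas dynamics}
The density $\rho\ge0$ and the momentum $m=\rho u$ of a polytropic gas in one space dimension obey
\begin{equation}\label{euler}
\de_tU+\de_xf(U)=0,\qquad U=(\rho,m),\qquad f(U)=\Big(m,\frac{m^2}{\rho}+p(\rho)\Big).
\end{equation}
We fix any adiabatic exponent $\gamma>1$ and use the normalization
\[
\theta=\frac{\gamma-1}2,\qquad p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad c(\rho)=\sqrt{p'(\rho)}=\theta\rho^\theta .
\]
The characteristic speeds are $u\pm c$. The size of a state is measured by the sets
\[
\K_M:=\{(\rho,\rho u):\ \rho\ge0,\ |u|+\rho^\theta\le M\},\qquad M>0.
\]
They are compact and convex, they contain the vacuum, and $f$ is Lipschitz on each of them. Any flow with bounded density and velocity takes its values in some $\K_M$.

A left state $U_-$ and a right state $U_+$, with distinct positive densities, form an \emph{entropy shock} when
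\begin{equation}\label{RH}
u_--u_+=\phi(\rho_-,\rho_+),\qquad \phi(a,b):=\sqrt{\big(p(a)-p(b)\big)\big(b^{-1}-a^{-1}\big)}.
\end{equation}
Its speed is $s=(m_+-m_-)/(\rho_+-\rho_-)$. A classical way to construct large entropy solutions of \eqref{euler} is to let $\eps\to0$ in
\begin{equation}\label{visc}
\de_tU+\de_xf(U)=\eps\de_x^2U,
\end{equation}
see \cite{DiP,LPT,LPS}. For this system an entropy shock becomes a traveling wave $S((x-st)/\eps)$. The \emph{viscous shock profile} $S$ has positive density and solves
\begin{equation}\label{profile}
S'=f(S)-f(U_-)-s(S-U_-),\qquad S(\pm\infty)=U_\pm .
\end{equation}
Such a profile exists whatever the strength of the shock (Lemma \ref{lem-prof}).

\subsection{The uniform controllability problem}
Given $L,T>0$, consider the control system
\begin{equation}\label{cont}
\left\{\begin{aligned}
\de_tU^\eps+\de_xf(U^\eps)&=\eps\de_x^2U^\eps, &&t\in(0,T),\ x\in(-L,L),\\
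U^\eps(t,\pm L)&=h^\eps_\pm(t), &&t\in(0,T),\\
U^\eps(0,x)&=U_0(x), &&x\in(-L,L).
\end{aligned}\right.
\end{equation}
A \emph{solution} is a distributional solution in $C([0,T];L^2(-L,L))$, with values in some $\K_M$, which is continuous on $[0,T]\times[-L,L]$ away from finitely many lines $t=\mathrm{const}$. It is determined by $U_0$ and $h^\eps_\pm$. Indeed, the difference $V$ of two solutions solves a heat equation with zero data and a source $\de_xB$ with $|B|\le C|V|$, so it vanishes by the energy estimate.

We want to bring $U_0$ \emph{exactly} to a prescribed target, in a time independent of $\eps$, with controls that stay bounded as $\eps\to0$. When this is possible, the viscous and the inviscid systems are controlled by a single strategy.

\subsection{Control of the inviscid system}
An \emph{entropy solution} of \eqref{euler} on $[0,T]\times(-L,L)$ is a distributional solution, weakly continuous in time and with values in some $\K_M$, such that $\de_t\eta_\psi(U)+\de_xq_\psi(U)\le0$ for all the pairs \eqref{weak} below with $\psi\in C^2$ convex. The inequality includes the initial datum. As in \cite{G07}, controllability means the existence of an entropy solution with prescribed initial and final states.

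For systems, this property depends on the equation. Bressan and Coclite \cite{BC} found genuinely nonlinear $2\times2$ systems for which some small $BV$ data cannot be driven to any constant state by a small $BV$ solution. Glass \cite{G07} showed that isentropic gas dynamics behaves better. By front tracking, he steers small $BV$ perturbations of a constant state to small $BV$ perturbations of another one which satisfy a one-sided condition. The non-isentropic system is treated in \cite{G14}. These results require data of small total variation, away from vacuum, and they do not address the viscous system.

\subsection{Related results}
Uniform controllability was introduced by Coron and Guerrero \cite{CG} for a linear transport equation with constant speed. The exact uniform control times for their problem were recently found by Koike and Laheurte \cite{KL}. Variable speeds are studied in \cite{GL,LL21,LL23}. For nonlinear equations, Glass and Guerrero \cite{GG} proved the uniform exact controllability of the Burgers equation to nonzero constants, and L\'eautaud \cite{Lea} extended it to general scalar fluxes.

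Laheurte \cite{Lah} considered a reference state containing a shock. He proved that the Burgers equation linearized at a steady viscous shock is uniformly null-controllable, and left open the nonlinear problem and the case of other conservation laws. That paper is our starting point. All of these works deal with a single equation. To our knowledge, no uniform exact controllability result was available for a nonlinear system of conservation laws.

\subsection{Main results}

\begin{thm}\label{thm1}
Let $\gamma>1$. Let $S$ be either a constant state of positive density or a viscous shock profile with speed $s\ne0$. There exist $\tau_*,M_*>0$, depending only on $\gamma$ and $S$, with the following property. Let
\[
L>0,\qquad \sigma\in[-L,L],\qquad T\ge\tau_*L,\qquad 0<\eps\le L,\qquad M\ge M_*.
\]
For every measurable $U_0:(-L,L)\to\K_M$ there are controls $h_\pm^\eps:(0,T)\to\K_M$ for which \eqref{cont} has a solution with values in $\K_M$ satisfying
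\[
U^\eps(T,x)=S\Big(\frac{x-\sigma}{\eps}\Big),\qquad x\in[-L,L].
\]
\end{thm}

\begin{remark}
The datum is not assumed to be small, regular, or away from vacuum, and the time does not depend on it. The targets include the gas at rest, where waves travel in both directions. They also include the sonic states $|u|=c$, although the system linearized there contains the equation $\de_tv=\eps\de_x^2v$, whose control cost blows up as $\eps\to0$. The only constant state left out is the vacuum, which the strong maximum principle for $\rho$ rules out.
\end{remark}

The controlled trajectories have a limit as the viscosity vanishes.

\begin{thm}\label{thm2}
Let $U_1$ be a constant state of positive density, or an entropy shock of any speed, zero included, located at $\sigma\in(-L,L)$. There exist $\tau_*,M_*>0$, depending only on $\gamma$ and on the values taken by $U_1$, such that for all $T\ge\tau_*L$, $M\ge M_*$ and all measurable $U_0:(-L,L)\to\K_M$, system \eqref{euler} has an entropy solution $U$ with values in $\K_M$ and
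\[
U(0)=U_0,\qquad U(T)=U_1 .
\]
If $U_1$ is constant or the shock speed is not zero, $U$ is the almost everywhere limit of solutions given by Theorem \ref{thm1} along a sequence $\eps\to0$.
\end{thm}

In Section \ref{sec-scalar} we return to the setting of \cite{Lah}, with two controls. Theorem \ref{thm3} gives the global uniform exact controllability of the \emph{nonlinear} equation to a steady viscous shock, for the Burgers flux and for any other analytic flux, convex or not.

The main difficulty in Theorem \ref{thm1} is that there is neither a comparison principle nor a uniform $BV$ bound for large solutions of \eqref{visc}. We show that a fast incoming stream nevertheless sweeps any bounded disturbance out of the interval, up to an error $e^{-A/\eps}$ with $A$ as large as we wish. This follows from a pointwise inequality between two entropies, proved in Section \ref{sec-entropy}. Theorem \ref{thm1} is proved in Section \ref{sec-main} and Theorem \ref{thm2} in Section \ref{sec-limit}. Appendix \ref{app} contains the tool that removes exponentially small errors.

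Several ingredients come from earlier work. Balancing an exponential dissipation against an exponential control cost is the method of \cite{CG}. Sending large shocks through the domain, in the spirit of Coron's return method \cite{Cor}, is done in \cite{G07,GG,Lea}. Entropies concentrated near an extreme value of a Riemann invariant go back to Lax \cite{Lax}. Our weighted energy is related to the interaction functionals of Bony \cite{Bony} and Golse--Perthame \cite{GP}; see \cite{AMT,Tal} for recent work on bounded solutions of inviscid $2\times2$ systems.

Some questions remain open. We do not determine the best time $\tau_*$, and we do not treat the Navier--Stokes viscosity. We also do not know whether a \emph{steady} viscous shock of the system can be reached exactly in a uniform time. Theorem \ref{thm1} only gives uniform approximate controllability to it in $L^\infty$, because if $(\rho,m)$ is a steady profile then $(\rho,m+s\rho)$ is a profile with speed $s$.

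\section{Entropy analysis of the system}\label{sec-entropy}

Put $\Theta:=\max(1,\theta)$ and $z:=u-\rho^\theta$. We call a constant state $\bar U=(\bar\rho,\bar\rho\bar u)$ \emph{fast} if
\begin{equation}\label{fast}
\bar\rho>0,\qquad \bar u>\Theta\bar\rho^{\,\theta}.
\end{equation}
A bar denotes evaluation at $\bar U$. Define $\Pi$ by $\Pi''=c^2/\rho$ and $\Pi(\bar\rho)=\Pi'(\bar\rho)=0$. Then $\rho\Pi'-\Pi=p-\bar p$ and $\Pi(0)=\bar p$. With $v:=u-\bar u$, the relative energy and its flux are
\begin{equation}\label{rel}
\eta=\tfrac12\rho v^2+\Pi(\rho),\qquad q=u\eta+v(p-\bar p)=\bar u\eta+\rho v\big(\tfrac12v^2+\Pi'(\rho)\big).
\end{equation}
On $\K_M$ we have $(\rho-\bar\rho)^2\le C\Pi(\rho)$ and $m-\bar m=\rho v+\bar u(\rho-\bar\rho)$, so that
\begin{equation}\label{coerc}
|U-\bar U|^2\le C\eta(U).
\end{equation}
We also use the weak entropies of Lions, Perthame and Tadmor \cite{LPT}. For $\psi\in C^2(\R)$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$, the functions
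\begin{equation}\label{weak}
\begin{aligned}
\eta_\psi&=\rho\int_{-1}^1\psi(u+\zeta\rho^\theta)(1-\zeta^2)^\lambda\dd\zeta,\\
q_\psi&=\rho\int_{-1}^1(u+\theta\zeta\rho^\theta)\,\psi(u+\zeta\rho^\theta)(1-\zeta^2)^\lambda\dd\zeta
\end{aligned}
\end{equation}
form an entropy--entropy flux pair, and $\eta_\psi$ is convex in $(\rho,m)$ when $\psi$ is convex.

\begin{Lemma}\label{lem-key}
Let $\bar U\in\K_M$ be fast. There exist $\alpha>0$ and a nonnegative convex $\psi\in C^3(\R)$ such that the pair $(H,J):=(\eta_\psi,q_\psi)$ vanishes near $\bar U$ and
\begin{equation}\label{key}
(1+H)\,q-J\,\eta\ge\alpha\,\eta\qquad\text{on }\K_M.
\end{equation}
\end{Lemma}

\begin{remark}
The velocity $q/\eta$ of the relative energy can be negative, since large waves can travel upstream. Inequality \eqref{key} says that it always exceeds the velocity $J/(1+H)$ of the entropy $1+H$. We shall therefore measure distances with the density $1+H$.
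\end{remark}

\begin{proof}
We regard all quantities as continuous functions of $(\rho,u)$ on the compact set $\{\rho\ge0,\ |u|+\rho^\theta\le M\}$.

\textbf{Step 1. Lower bounds on the energy flux.}
For $0<\rho\le\bar\rho$,
\[
\Pi'(\rho)^2=2\int_\rho^{\bar\rho}|\Pi'(r)|\frac{c(r)^2}{r}\dd r\le\frac{2\bar c^{\,2}}{\rho}\Pi(\rho).
\]
For $\rho>\bar\rho$, using $(\Pi/\rho)'=(p-\bar p)/\rho^2$,
\[
(p(\rho)-\bar p)^2=2\int_{\bar\rho}^\rho r^2c(r)^2\Big(\frac{\Pi(r)}r\Big)'\dd r<2\rho\,c(\rho)^2\,\Pi(\rho).
\]
We combine these with $\eta\ge|v|\sqrt{2\rho\Pi}$. The first one gives $\rho|v\Pi'|\le\bar c\eta$ for $\rho\le\bar\rho$. As $\Pi'\ge0$ for $\rho\ge\bar\rho$, the last expression in \eqref{rel} yields
\begin{equation}\label{q1}
q\ge(\bar u-\bar c)\eta\qquad\text{if }v\ge0.
\end{equation}
Next, we claim that
\begin{equation}\label{q2}
q-(u-c)\eta=c\eta+v(p-\bar p)>0\qquad\text{if }v<0\text{ or }z<\bar z.
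\end{equation}
For $\rho>\bar\rho$ this follows from the second inequality above. For $\rho\le\bar\rho$, either assumption gives $v<0$. Both terms are then nonnegative, and they do not vanish together.

\textbf{Step 2. The region where the energy moves to the right.}
By \eqref{fast} we can choose $z_1<z_2<\bar z$ with
\[
\alpha:=\bar u-\Theta(\bar u-z_1)>0 .
\]
Note that $\alpha<\bar u-\bar c$. If $v<0$ and $z\ge z_1$, then
\[
\bar u-(u-c)=|v|+\theta\rho^\theta\le\Theta(\bar u-z)\le\bar u-\alpha .
\]
Thus \eqref{q1} and \eqref{q2} give $q\ge\alpha\eta$ whenever $z\ge z_1$. Moreover $\eta\to\bar p$ and $q\to\bar u\bar p$ as $\rho\to0$, uniformly in $u$. Hence, for some $\rho_1>0$,
\begin{equation}\label{q3}
q\ge\alpha\eta\qquad\text{outside }\mathcal B:=\{z\le z_1,\ \rho\ge\rho_1\}.
\end{equation}
By \eqref{q2} and compactness, there is also $\beta>0$ such that
\begin{equation}\label{q4}
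q\ge(u-c+2\beta)\eta\qquad\text{if }z\le z_2 .
\end{equation}

\textbf{Step 3. A slow entropy.}
Let $\psi_N(\xi)=(z_2-\xi)_+^N$ with $N\ge4$, and let $(\eta_N,q_N)$ be the pair \eqref{weak}. It vanishes if $z\ge z_2$ or $\rho=0$, and $\eta_N>0$ otherwise. We claim that, for $N$ large,
\begin{equation}\label{q5}
q_N\le(u-c+\beta)\eta_N .
\end{equation}
Let $d:=z_2-z\in(0,2M]$ and $y:=(1+\zeta)\rho^\theta$. Then
\[
q_N-(u-c)\eta_N=\theta\rho\int_{-1}^1y\,(d-y)_+^N(1-\zeta^2)^\lambda\dd\zeta .
\]
Put $b=\beta/(2\theta)$. The set $\{y\le b\}$ contributes at most $\frac\beta2\eta_N$. The set $\{y>b\}$ contributes nothing if $d\le b$, and at most $C\rho(d-b)^N$ if $d>b$. In the latter case $\eta_N\ge C^{-1}\rho(d-b/2)^N$, because $y\le b/2$ when $1+\zeta\le b/(2M)$. The constants do not depend on $N$, and
\[
\Big(\frac{d-b}{d-b/2}\Big)^N\le\Big(1-\frac b{4M}\Big)^N .
\]
This proves \eqref{q5} for $N$ large.

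\textbf{Step 4. Conclusion.}
By \eqref{q4} and \eqref{q5}, $\eta_Nq-q_N\eta\ge\beta\eta_N\eta$ everywhere. For $\psi=\Lambda\psi_N$ with $\Lambda>0$ we get
\[
(1+H)q-J\eta\ge q+\Lambda\beta\,\eta_N\eta .
\]
Outside $\mathcal B$, \eqref{key} follows from \eqref{q3}. On the compact set $\mathcal B$ the product $\eta_N\eta$ is positive, so \eqref{key} holds there for $\Lambda$ large.
\end{proof}

\section{Proof of the uniform controllability}\label{sec-main}

\subsection{Scheme of the proof}\label{sec-scheme}
In the stretched variables $(t/\eps,x/\eps)$, still denoted by $(t,x)$, the equation and the interval become
\begin{equation}\label{one}
\de_tU+\de_xf(U)=\de_x^2U,\qquad x\in[-R,R],\qquad R:=L/\eps\ge1 .
\end{equation}
A duration $\tau R$ corresponds to the original duration $\tau L$. Constants never depend on $R$.

We need three lemmas. The first says that a fast stream clears the interval.

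\begin{Lemma}\label{lem-flush}
Let $\bar U\in\K_M$ be fast. There is $C>0$ such that, for all $R\ge1$ and all measurable $U_0:\R\to\K_M$ equal to $\bar U$ outside $[-R,R]$, equation \eqref{one} has a solution on $[0,\infty)\times\R$ with datum $U_0$ and the following properties. It takes values in $\K_M$, belongs to $\bar U+C([0,\infty);L^2(\R))$, is continuous for $t>0$, and satisfies
\begin{equation}\label{flush}
|U(t,x)-\bar U|\le e^{CR-t/C}\qquad\text{for }t\ge1,\ x\le R.
\end{equation}
\end{Lemma}

The second removes exponentially small errors. It holds for any system of the form \eqref{one}, with any number of equations.

\begin{Lemma}\label{lem-loc}
Let $\bar U(x)$ be a smooth steady solution of \eqref{one} on $\R$, with values in a compact set $\mathcal O$ near which $f$ is real analytic. Let $\delta>0$ and $s\in\R$. There is $A=A(f,\mathcal O,\delta,s)$ such that the following holds on $[-R,R]$ for all $R\ge1$.
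\begin{enumerate}
\item[(i)] If $\|U_0-\bar U\|_{L^\infty(-R,R)}\le e^{-AR}$, then $U_0$ can be steered to $\bar U$ in time $3R$.
\item[(ii)] Suppose that $\bar U$ is constant and that $S(x-st)$ is a traveling wave with $S(-\infty)=\bar U$ and $|S(0)-\bar U|\le e^{-AR}$. Then $\bar U$ can be steered to $S(\cdot-sR)$ in time $R$.
\end{enumerate}
In both cases the trajectory satisfies $|U-\bar U|\le\delta e^{-R}$.
\end{Lemma}

The third is a classical phase plane fact, which we prove for completeness.

\begin{Lemma}\label{lem-prof}
Every entropy shock has a viscous profile. Every profile converges exponentially to its end states.
\end{Lemma}

We first deduce Theorem \ref{thm1}. We use the invariance of \eqref{visc} and of $\K_M$ under the reflection $(x,u)\mapsto(-x,-u)$.

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1. Reaching a fast state.}
Let $\bar U$ be fast and $M_0:=\bar u+\bar\rho^{\,\theta}$. Choose $\delta$ so that the $\delta$-neighborhood of $\bar U$ lies in $\K_{2M_0}$. Given a datum with values in $\K_{2M_0}$, extend it by $\bar U$ and follow the solution of Lemma \ref{lem-flush}. After a fixed multiple of $R$, it is within $e^{-AR}$ of $\bar U$ on $[-R,R]$, and Lemma \ref{lem-loc}(i) applies. In the original variables, we have found $\tau_0$ such that, for all $\eps\le L$, every datum in $\K_{2M_0}$ can be steered to $\bar U$ in time $\tau_0L$ without leaving $\K_{2M_0}$.

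Larger data are handled by scaling. For $\ell\ge1$ let $D_\ell(\rho,m)=(\ell^{1/\theta}\rho,\ell^{1+1/\theta}m)$, so that $D_\ell\K_M=\K_{\ell M}$. If $U$ solves \eqref{visc} with viscosity $\eps/\ell$, then $D_\ell U(\ell t,x)$ solves it with viscosity $\eps$. Hence every datum in $\K_{2\ell M_0}$ can be steered to the constant $D_\ell\bar U\in\K_{\ell M_0}$ in time $\tau_0L/\ell$, without leaving $\K_{2\ell M_0}$.

Let $M\ge2M_0$. Apply this successively with $\ell_j=2^{-j}M/(2M_0)$, $j=0,1,\dots$, as long as $\ell_j>1$, and once more with $\ell=1$. Since $\sum_j\ell_j^{-1}\le2$, every datum in $\K_M$ is steered to $\bar U$ within $\K_M$, in a time at most $3\tau_0L$.

\textbf{Step 2. Letting a shock in.}
Let $S$ be a profile with speed $s<0$ and end states $U_\pm$. Let $A$ be large enough for Lemma \ref{lem-loc} to hold at both $U_-$ and $U_+$, with $\delta=\frac12\min(\rho_-,\rho_+)$. By Lemma \ref{lem-prof} there is $d\ge1+|s|$ such that, for all $R\ge1$,
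\[
|S(\xi)-U_\pm|\le e^{-AR}\qquad\text{if }\pm\xi\ge(d-1)R .
\]
By Lemma \ref{lem-loc}(ii), we can start from $U_-$ at time $0$ and join the wave $S(x-dR-st)$ at time $R$. We then follow this wave. Its center $dR+st$ reaches $\sigma/\eps$ at a time between $R$ and $(d+1)R/|s|$. If instead we wait until the center is at $-dR$, Lemma \ref{lem-loc}(i) brings us to $U_+$.

Thus, in the original variables, $U_-$ can be steered both to $S((x-\sigma)/\eps)$ and to $U_+$ in a time at most $CL$. These trajectories stay in a fixed compact subset of $\{\rho>0\}$, hence in some $\K_{M_1}$.

\textbf{Step 3. General targets.}
Let $U_+$ be a constant target. By reflection, assume $u_+\le0$. For $0<\rho_-<\rho_+$, define $u_-$ by \eqref{RH}. The shock $(U_-,U_+)$ has speed
\[
s=u_+-\frac{\rho_-(u_--u_+)}{\rho_+-\rho_-}<0 .
\]
As $\rho_-\to0$ we have $u_-\to+\infty$, so we can choose $\rho_-$ such that $U_-$ is fast. Step 1 takes any datum to $U_-$, and Step 2 takes $U_-$ to $U_+$.

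If the target is a moving shock, assume by reflection that $s<0$. We first reach its left state, which is constant, and then apply Step 2.

In both cases the total time is at most $\tau_*L$ and the trajectory stays in $\K_M$ for $M\ge M_*$, where $\tau_*$ and $M_*$ depend only on $\gamma$ and $S$. To arrive exactly at time $T$, we wait at one of the constant states. The controls are the boundary values of the trajectory.
\end{proof}

\subsection{Evacuation by a fast stream. Proof of Lemma \ref{lem-flush}}\label{sec-flush}
We use the following classical result \cite{CCS,DiP,Chen,LPS}. If a smooth datum takes values in $\K_M\cap\{\rho>0\}$ and equals $\bar U$ outside a compact set, then \eqref{visc} has a global smooth solution on the line with values in $\K_M$, whose density is bounded away from zero on bounded time intervals. We call such solutions \emph{regular}. By Duhamel's formula, $U-\bar U$ and its derivatives decay faster than any exponential as $|x|\to\infty$, locally uniformly in time. This justifies the integrations by parts below.

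\textbf{Step 1. Reduction to regular solutions.}
Let $(\varrho_n)$ be mollifiers supported in $[-1,1]$ and let $U_0^n=(1-\frac1n)\varrho_n*U_0+\frac1n\bar U$. Since $\K_M$ is convex, these data generate regular solutions $U^n$. They equal $\bar U$ outside $[-2R,2R]$. Since $f$ is Lipschitz on $\K_M$,
\[
\|U^n(t)-U^k(t)\|_{L^2}\le e^{Ct}\|U^n_0-U^k_0\|_{L^2}.
\]
So $U^n$ converges in $\bar U+C([0,\infty);L^2)$ to a solution with values in $\K_M$. The limit is continuous for $t>0$ by Duhamel's formula. It is therefore enough to prove \eqref{flush} for a regular solution whose datum equals $\bar U$ outside $[-2R,2R]$, with $C$ depending only on $\gamma$, $M$ and $\bar U$.

\textbf{Step 2. The weight.}
Let $\alpha,H,J$ be given by Lemma \ref{lem-key}. Along the solution,
\begin{gather}
\eta_t+q_x=\eta_{xx}-D,\qquad D=\theta^2\rho^{\gamma-2}\rho_x^2+\rho u_x^2,\label{bal}\\
H_t+J_x\le H_{xx},\qquad |H_x|\le C\big(|\rho_x|+\rho|u_x|\big).\label{balH}
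\end{gather}
The last bound comes from differentiating \eqref{weak}. The functions $H$ and $J$ have compact support in $x$, locally uniformly in time. For a parameter $0<r\le\min(1,\bar\rho/2)$, set
\[
\mu:=r^\gamma,\qquad \Phi(t,x):=x-\int_x^{\infty}H(U(t,y))\dd y,\qquad \omega:=e^{-\mu\Phi}.
\]
Until $r$ is fixed, constants do not depend on it. We have $\Phi_x=1+H$, and \eqref{balH} gives $\Phi_t\ge H_x-J$. Therefore
\begin{equation}\label{omega}
\omega_x=-\mu(1+H)\omega,\qquad \omega_t+\omega_{xx}\le\big(\mu J-2\mu H_x+\mu^2(1+H)^2\big)\omega .
\end{equation}
From \eqref{bal}, \eqref{omega} and \eqref{key} we obtain
\begin{equation}\label{E1}
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}\int_\R\omega\eta&=\int_\R\big((\omega_t+\omega_{xx})\eta+\omega_xq-\omega D\big)\\
&\le\int_\R\omega\big(-\alpha\mu\eta+C\mu^2\eta+2\mu|H_x|\eta-D\big).
\end{aligned}
\end{equation}

\textbf{Step 3. A correction near vacuum.}
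For $\gamma>2$, the dissipation $D$ does not control $\rho_x^2$ where $\rho$ is small. We add a truncated function of the density, as in \cite{LPS}. Let $G(\rho)=\frac12(r-\rho)_+^2$. The equation $\rho_t=(\rho_x-m)_x$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int_\R\omega G=\int_\R\Big((\omega_t+\omega_{xx})G+\omega_xG'(\rho)m+\omega\mathbf 1_{\{\rho<r\}}(m\rho_x-\rho_x^2)\Big).
\]
The integrand vanishes outside $\{\rho<r\}$. On this set $G\le r^2$, $|G'|\le r$, $|m|\le Mr$ and $\eta\ge\Pi(\bar\rho/2)>0$. Hence $G\le Cr^2\eta$, and
\begin{equation}\label{E2}
\frac{\mathrm d}{\mathrm dt}\int_\R\omega G\le\int_\R\omega\Big(Cr^2\eta+C\mu|H_x|\eta-\tfrac12\mathbf 1_{\{\rho<r\}}\rho_x^2\Big).
\end{equation}
Define
\[
E(t):=\int_\R\omega\Big(\eta+\frac\mu rG\Big)\dd x .
\]
Note that $\mu/r=r^{\gamma-1}\le1$. Where $\rho\ge r$ we have $\rho^{\gamma-2}\ge M^{-1/\theta}\mu/r$. So, by \eqref{balH}, there is a constant $C_1$ such that
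\[
D+\frac\mu{2r}\mathbf 1_{\{\rho<r\}}\rho_x^2\ge\frac{\mu}{C_1r}H_x^2 .
\]
We add \eqref{E1} and $\mu/r$ times \eqref{E2}. Young's inequality and the boundedness of $\eta$ give
\[
E'\le\mu\int_\R\omega\Big(-(\alpha-Cr)\eta+C|H_x|\eta-\frac{H_x^2}{C_1r}\Big)\le-\mu(\alpha-C_2r)\int_\R\omega\eta .
\]
We now fix $r\le\alpha/(2C_2)$. Since $G\le C\eta$, we get $E'\le-E/C$.

\textbf{Step 4. The pointwise bound.}
At $t=0$ the integrand of $E$ is supported in $[-2R,2R]$, where $\Phi\ge-CR$. Thus $E(0)\le e^{CR}$. At all times $\Phi\le x$, because $H\ge0$. By \eqref{coerc}, the function $Y:=e^{-\mu x/2}(U-\bar U)$ satisfies
\[
\|Y(t)\|_{L^2(\R)}^2\le CE(t)\le Ce^{CR-t/C}.
\]
Since $f$ is Lipschitz on $\K_M$, we have $Y_t-Y_{xx}=B_0+\de_xB_1$ with $|B_0|+|B_1|\le C|Y|$. For $0<\tau\le1$, Duhamel's formula gives
\[
\|Y(t+\tau)\|_{L^\infty}\le C\tau^{-1/4}\|Y(t)\|_{L^2}+C\int_0^\tau(\tau-\tau')^{-1/2}\|Y(t+\tau')\|_{L^\infty}\dd\tau' .
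\]
The singular Gronwall inequality yields $\|Y(t+1)\|_{L^\infty}\le C\|Y(t)\|_{L^2}$. This proves \eqref{flush}. \qed

\subsection{Removal of small errors. Proof of Lemma \ref{lem-loc}}
Write $U=\bar U+V$. The equation becomes
\begin{equation}\label{eqV}
V_t+\de_xF(x,V)=V_{xx},\qquad F(x,V):=f(\bar U(x)+V)-f(\bar U(x)).
\end{equation}
The map $F(x,\cdot)$ vanishes at $0$. It is holomorphic and bounded on a complex neighborhood of $0$, uniformly in $x$. Let
\[
\Omega:=\{t\in\C:\ \operatorname{dist}(t,[0,R])<R\}.
\]
We say that a real solution $V$ of \eqref{eqV} on $[0,R]\times[-R,R]$ is \emph{$A$-small} if $t\mapsto V(t,\cdot)$ extends to a holomorphic map from $\Omega$ to $C^0([-R,R])$ bounded by $e^{-AR}$. By Theorem \ref{thm-glue} in the appendix, there is $A_0$ such that one can pass from any $A_0$-small solution to any other during $[0,R]$, keeping $|V|\le\delta e^{-R}$. The zero solution is $A_0$-small, so it remains to produce the other one.

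\emph{Proof of} (i). Extend $V_0=U_0-\bar U$ by zero. On the sector $\Sigma=\{0<|t|<4R,\ |\arg t|<\pi/4\}$, the operators $e^{t\de_x^2}$ and $|t|^{1/2}\de_xe^{t\de_x^2}$ are bounded on $L^\infty(\R)$ by an absolute constant $C_3$. Consider the equation
\[
V(t)=e^{t\de_x^2}V_0-t\int_0^1\de_xe^{(1-\tau)t\de_x^2}F(\cdot,V(\tau t))\dd\tau
\]
for holomorphic maps $V:\Sigma\to C_b(\R)$, with the norm $\sup_\Sigma e^{-B|t|}\|V(t)\|_{L^\infty}$. As long as $V$ stays in a fixed small neighborhood of $0$, the integral term has Lipschitz constant $CB^{-1/2}$. Fix $B$ so that this is at most $\frac12$. For $A$ large, the contraction principle gives a solution with
\[
\sup_\Sigma\|V(t)\|_{L^\infty}\le2C_3e^{(4B-A)R}\le\min(e^{-A_0R},\delta e^{-R}).
\]
It is real for real $t$. Since $2R+\Omega\subset\Sigma$, the solution $V(2R+\cdot)$ is $A_0$-small. We follow $V$ on $[0,2R]$ and pass to zero during $[2R,3R]$.

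\emph{Proof of} (ii). The function $V=S-\bar U$ solves $V'=F(V)-sV$. The right-hand side is holomorphic and bounded by $C|V|$ near $0$. By Picard iteration, if $A$ is large then $V$ extends holomorphically to the disc $|\xi|<2(1+|s|)R$, with $|V(\xi)|\le e^{C|\xi|-AR}$. This disc contains $x-st$ for $|x|\le R$ and $t\in\Omega$. So $V(x-st)$ is $A_0$-small for $A$ large, and we can pass from zero to it. \qed

\subsection{Existence of the profiles. Proof of Lemma \ref{lem-prof}}
By reflection we may assume $\rho_-<\rho_+$. Replacing $m$ by $m-s\rho$, we may assume $s=0$. Then \eqref{RH} says that $m_-=m_+=:j>0$ and that $j^2/\rho_\pm+p(\rho_\pm)$ have a common value $P$. With $y=m-j$, equation \eqref{profile} reads
\[
\rho'=y,\qquad y'=\frac{(j+y)^2}{\rho}+p(\rho)-P .
\]
The equilibria are given by $y=0$ and the zeros of the strictly convex function $j^2/\rho+p(\rho)-P$. These are $\rho_-$ and $\rho_+$, and the derivative $c^2-u^2$ of this function is negative at $\rho_-$ and positive at $\rho_+$. The eigenvalues at an equilibrium are $u\pm c$. Thus $(\rho_-,0)$ is a source and $(\rho_+,0)$ is a saddle. Both are hyperbolic, which gives the exponential convergence.

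The stable direction of the saddle is $(1,u_+-c_+)$, with $u_+-c_+<0$. So one branch of its stable manifold approaches it from inside the triangle
\[
\rho_-<\rho<\rho_+,\qquad 0<y<u_-(\rho-\rho_-).
\]
The vector field points strictly outward on the sides, except at the two equilibria. Indeed $y'<0$ on the bottom side, $\rho'>0$ on the vertical side, and $y'-u_-\rho'=p(\rho)-p(\rho_-)>0$ on the third side. The branch therefore stays in the triangle for all negative times. Along it $\rho$ is monotone and $y'$ is bounded, so it converges backward to an equilibrium, which must be $(\rho_-,0)$. \qed

\section{Passage to the inviscid limit}\label{sec-limit}

We prove Theorem \ref{thm2}. We use the compactness theorem for the viscosity method, due to DiPerna \cite{DiP} and extended to all $\gamma>1$ in \cite{LPT,LPS}: if $\eps_n\to0$, any sequence of regular solutions of \eqref{visc} with viscosities $\eps_n$ and values in a fixed $\K_M$ has a subsequence converging almost everywhere. By Step 1 of Section \ref{sec-flush} and a diagonal argument, it also applies to the solutions of Lemma \ref{lem-flush}, written in the original variables.

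\subsection{Constant states and moving shocks}
If $U_1$ is a shock, let $S$ be its profile. Otherwise let $S=U_1$. The trajectory $U^\eps$ of Section \ref{sec-scheme} consists of finitely many pieces, whose number and durations do not depend on $\eps$. The pieces coming from Lemma \ref{lem-flush} converge almost everywhere along a subsequence. Those coming from Lemma \ref{lem-loc} converge uniformly to constants. The traveling waves converge to shocks. So $U^\eps\to U$ almost everywhere along a sequence, and $U$ takes values in $\K_M$.

For convex $\psi$, each piece satisfies
\[
\de_t\eta_\psi(U^\eps)+\de_xq_\psi(U^\eps)\le\eps\de_x^2\eta_\psi(U^\eps),
\]
since it is a smooth solution with positive density or a limit of such solutions. As $U^\eps\in C([0,T];L^2)$, the inequality holds across the junctions and with the initial datum. It passes to the limit, and so does the equation. Finally, $\de_tU^\eps$ is bounded in $L^\infty(0,T;H^{-2})$. Hence $U$ is weakly continuous and $U^\eps(t)\rightharpoonup U(t)$ for every $t$. In particular $U(0)=U_0$ and $U(T)=U_1$.

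\subsection{Steady shocks}
Let $(U_-,U_+)$ be an entropy shock with speed zero. By reflection, assume $\rho_-<\rho_+$, so that $u_\pm>0$. We produce it by a collision of two moving shocks.

Choose $\rho_a\in(0,\rho_-)$ so small that $u_a:=u_--\phi(\rho_-,\rho_a)<0$. The number $\phi(a,b)$ increases when the interval between $a$ and $b$ is enlarged. So the function
\[
r\mapsto\phi(\rho_-,\rho_a)+\phi(\rho_a,r)-\phi(\rho_-,\rho_+)-\phi(\rho_+,r)
\]
is negative at $\rho_a$ and positive at $\rho_+$. Let $\rho_b\in(\rho_a,\rho_+)$ be a zero, and set
\[
u_b:=u_a-\phi(\rho_a,\rho_b)=u_+-\phi(\rho_+,\rho_b).
\]
By \eqref{RH}, the pairs $(U_-,U_a)$, $(U_a,U_b)$ and $(U_+,U_b)$ are entropy shocks. Their speeds are respectively larger than $u_->0$, smaller than $u_b<0$, and larger than $u_+>0$. They satisfy all the entropy inequalities, since they have viscous profiles.

Let the first two shocks meet at $(t_0,\sigma)$, and continue for $t>t_0$ with the shocks $(U_-,U_+)$ and $(U_+,U_b)$. On $(-L,L)$, this entropy solution equals $U_a$ for $t\le t_0-CL$ and $U_1$ for $t\ge t_0+CL$. We already know how to reach the constant $U_a$, so Theorem \ref{thm2} is proved. \qed

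\section{The case of scalar steady shocks}\label{sec-scalar}

\subsection{Setting and statement of the result}
In this section $f:\R\to\R$ is real analytic. Let $S$ be a steady shock profile satisfying the Lax condition:
\[
S'=f(S)-f(u_-),\qquad S(\pm\infty)=u_\pm,\qquad f'(u_-)>0>f'(u_+).
\]
For $f(u)=u^2/2$ and $u_\pm=\mp1$, this is the profile $S(\xi)=-\tanh(\xi/2)$ around which the equation is linearized in \cite{Lah}. We consider bounded solutions of the nonlinear problem
\begin{equation}\label{scal}
\de_tu^\eps+\de_xf(u^\eps)=\eps\de_x^2u^\eps,\qquad u^\eps(t,\pm L)=h^\eps_\pm(t),\qquad u^\eps(0)=u_0 .
\end{equation}

\begin{thm}\label{thm3}
For every $M>0$ there is $\tau_*=\tau_*(f,S,M)$ with the following property. Let $L>0$, $|\sigma|\le L$, $T\ge\tau_*L$, $0<\eps\le L$ and $\|u_0\|_{L^\infty}\le M$. There are controls with
\[
\|h^\eps_\pm\|_{L^\infty(0,T)}\le M+2\|S\|_{L^\infty}
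\]
such that the solution of \eqref{scal} satisfies $u^\eps(T,x)=S((x-\sigma)/\eps)$.
\end{thm}

\subsection{Proof of Theorem \ref{thm3}}
As in \cite{Lah}, we cancel the mass of the perturbation and then use dissipation. For the second part we apply the maximum principle to a primitive, an idea that goes back to Il'in and Oleinik \cite{IO}. We work in the stretched variables, where the target is $\bar u=S(\cdot-x_0)$ with $x_0=\sigma/\eps\in[-R,R]$.

\textbf{Step 1. Canceling the mass.}
Let $V_0=u_0-\bar u$ on $(-R,R)$ and $M'=M+\|S\|_{L^\infty}$. Extend $V_0$ by the constant $-\frac1{2R}\int_{-R}^RV_0$ on $(R,3R)$, and by zero elsewhere. Then $W_0(x):=\int_{-\infty}^xV_0$ is supported in $[-R,3R]$, and $|W_0|\le2M'R$.

Let $\bar u+V$ be the solution on the line with datum $\bar u+V_0$. By the maximum principle it is bounded by $M+2\|S\|_{L^\infty}$. With $F$ as in \eqref{eqV}, define
\begin{equation}\label{W}
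W(t):=e^{t\de_x^2}W_0-\int_0^te^{(t-\tau)\de_x^2}F(\cdot,V(\tau))\dd\tau .
\end{equation}
Then $W_x=V$ and $W_t+F(x,W_x)=W_{xx}$.

\textbf{Step 2. A barrier with small slope.}
Put $a=f'(\bar u)$ and define $g$ by
\[
g(x_0)=0,\qquad g'(x)=-\int_{x_0}^x\exp\Big(\int_y^xa\Big)\dd y .
\]
Then $ag'-g''=1$ and $g\le0$. By the Lax condition, $\int_y^xa\le C-|x-y|/C$ when $y$ lies between $x_0$ and $x$. Hence $|g'|\le C$.

Let $\Gamma(\xi)=\log(1+e^\xi)$, so that $0<\Gamma''\le\Gamma'\le1$ and $\xi_+\le\Gamma(\xi)\le e^\xi$. For $\mu\in(0,1]$ and $B>0$, set
\[
Z(t,x):=\Gamma\big(\mu(g(x)+BR-t/2)\big).
\]
We have
\[
Z_t+aZ_x-Z_{xx}=\frac\mu2\Gamma'-\mu^2(g')^2\Gamma'',\qquad |F(x,\pm Z_x)\mp aZ_x|\le C\mu^2\Gamma' .
\]
For a fixed small $\mu$, it follows that $Z$ is a supersolution and $-Z$ a subsolution of the equation for $W$. On $[-R,3R]$ we have $Z(0,\cdot)\ge\mu(B-C)R$. So $|W_0|\le Z(0,\cdot)$ on $\R$ if $B=B(M)$ is large. The functions $W$, $Z$ and their $x$-derivatives are bounded on bounded time intervals. The comparison principle therefore gives
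\[
|W(t,x)|\le Z(t,x)\le e^{\mu(BR-t/2)} .
\]

\textbf{Step 3. Conclusion.}
Since $|F(x,V)|\le C_M|V|$, differentiating \eqref{W} restarted at time $t$ gives
\[
\|V(t+\tau)\|_{L^\infty}\le C\tau^{-1/2}\|W(t)\|_{L^\infty}+C_M\int_0^\tau(\tau-\tau')^{-1/2}\|V(t+\tau')\|_{L^\infty}\dd\tau' .
\]
Hence $\|V(t+1)\|_{L^\infty}\le C_M'e^{\mu(BR-t/2)}$. After a time $\tau_1R$, with $\tau_1$ independent of $R$ and $x_0$, we can apply Lemma \ref{lem-loc}(i) with $\delta=\|S\|_{L^\infty}$. We reach $\bar u$ exactly at time $(\tau_1+3)R$, and then stay there. \qed

\appendix
\section{Gluing of exponentially small solutions}\label{app}

We keep the notation of \eqref{eqV} and the notion of $A$-small solution introduced below it. The method is to solve a Cauchy problem in the variable $x$, with data that are Gevrey in time. It is used by Guo and Littman \cite{GuL}, Martin, Rosier and Rouchon \cite{MRR}, and Laurent and Rosier \cite{LR}. What we need here is a version that loses only a factor $e^{CR}$.

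\begin{thm}\label{thm-glue}
For every $\delta>0$ there is $A_0=A_0(f,\mathcal O,\delta)$ such that the following holds for all $R\ge1$. If $V^0$ and $V^1$ are $A_0$-small, then \eqref{eqV} has a real continuous solution $V$ on $[0,R]\times[-R,R]$ with
\[
|V|\le\delta e^{-R},\qquad V=V^0\ \text{ for }t\le R/3,\qquad V=V^1\ \text{ for }t\ge2R/3 .
\]
\end{thm}

\begin{proof}
\textbf{Step 1. Gevrey norms.}
For a compact interval $I$, a function $v\in C^\infty(I)$ and $r>0$, let
\[
\|v\|_r:=\sum_{k\ge0}\frac{r^{2k}}{(2k)!}\sup_I|v^{(k)}| .
\]
Since $\binom kj\le\binom{2k}{2j}$, Leibniz' formula gives $\|vw\|_r\le\|v\|_r\|w\|_r$. Expand $F(y,\cdot)$ in a power series and decrease $\delta$ if necessary. We find $C_0$, independent of $I$, $r$ and $y$, such that
\begin{equation}\label{lip}
\|F(y,v)-F(y,w)\|_r\le C_0\|v-w\|_r\qquad\text{if }\|v\|_r,\|w\|_r\le\delta .
\end{equation}
By the binomial formula,
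\begin{equation}\label{cosh}
\mathcal C(x)v:=\sum_{j\ge0}\frac{x^{2j}}{(2j)!}v^{(j)}\qquad\text{satisfies}\qquad\|\mathcal C(x)v\|_r\le\|v\|_{r+|x|}.
\end{equation}

\textbf{Step 2. The sidewise Cauchy problem.}
Let $\I$ denote integration from $0$ to $x$. For a function $V$ which is continuous together with $V_t$, equation \eqref{eqV} means that
\begin{equation}\label{int}
V=g_0(t)+xg_1(t)+\I F(\cdot,V)+\I^2V_t
\end{equation}
for some functions $g_0,g_1$. Given $g_0$ and $g_1$, we solve
\begin{equation}\label{fix}
\begin{aligned}
V&=\sum_{j\ge0}\I^{2j}\de_t^j\big(g_0+xg_1+\I F(\cdot,V)\big)\\
&=\mathcal C(x)g_0+\int_0^x\mathcal C(x-y)\big[g_1+F(y,V(\cdot,y))\big]\dd y .
\end{aligned}
\end{equation}
Let $X_I$ be the Banach space of real functions on $I\times[-R,R]$ which are continuous together with all their time derivatives and satisfy
\[
\|V\|_{X_I}:=\sup_{|x|\le R}e^{-2C_0|x|}\|V(\cdot,x)\|_{2R-|x|}<\infty .
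\]
Let $\mathcal B_I$ be its closed ball of radius $b:=\delta e^{-(2C_0+1)R}$. On this ball $\|V(\cdot,x)\|_{2R-|x|}\le\delta e^{-R}$.

For $y$ between $0$ and $x$ we have
\[
2R-|x|+|x-y|=2R-|y|,\qquad |x-y|\le\tfrac12(2R-|y|).
\]
Assume that
\begin{equation}\label{data}
\|g_0\|_{2R}+R\|g_1\|_{2R}\le b/2 .
\end{equation}
For $V\in\mathcal B_I$, the second relation shows that the series in \eqref{fix} converges uniformly, with all its time derivatives. The first relation, with \eqref{lip} and \eqref{cosh}, shows that the right-hand side of \eqref{fix} is $\frac12$-Lipschitz on $\mathcal B_I$ and has norm at most $b/2$ at $V=0$. So \eqref{fix} has a unique solution in $\mathcal B_I$. Applying $\I^2\de_t$ term by term shows that it satisfies \eqref{int}. Its restriction to a subinterval $I'$ is the solution in $\mathcal B_{I'}$ for the restricted data.

\textbf{Step 3. Small solutions are fixed points.}
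Take $I=[0,R]$. If $v$ is holomorphic in $\Omega$ and $|v|\le1$ at distance at most $R/2$ from $I$, Cauchy's inequalities give
\begin{equation}\label{cauchy}
\|v\|_{2R}\le\sum_{k\ge0}(8R)^k\frac{k!}{(2k)!}\le e^{8R}.
\end{equation}
Hence $V^0,V^1\in\mathcal B_I$ if $A_0$ is large. Each $V^i$ satisfies \eqref{int} for some $g^i_0,g^i_1$. Evaluating \eqref{int} at $x=0$ and $x=1$ shows that these functions are holomorphic in $\Omega$, and bounded by $Ce^{-A_0R}$ at distance at most $R/2$ from $I$. By \eqref{cauchy},
\begin{equation}\label{gi}
\|g^i_0\|_{2R}+\|g^i_1\|_{2R}\le Ce^{(8-A_0)R}.
\end{equation}
Iterating \eqref{int} $j$ times leaves the remainder $\I^{2j}\de_t^jV^i$. It is bounded by $R^jj!/(2j)!$, which tends to zero. So $V^i$ solves \eqref{fix} with the data $g^i_0,g^i_1$.

\textbf{Step 4. A cutoff adapted to $R$.}
The numbers $a_j=\frac19\min(1,(R/j)^{3/2})$, $j\ge1$, are nonincreasing, and their sum is at most $R/3$. Take the infinite convolution of the uniform densities on the intervals $[0,a_j]$, and integrate it once. By \cite[Theorem 1.3.5]{Hor}, this gives $\chi\in C^\infty(\R;[0,1])$ with
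\[
\chi=1\ \text{ for }t\le R/3,\qquad\chi=0\ \text{ for }t\ge2R/3,\qquad|\chi^{(k)}|\le\frac{2^k}{a_1\cdots a_k}.
\]
Since $\prod_{j\ge1}\max(1,R/j)\le e^R$,
\begin{equation}\label{chi}
\|\chi\|_{2R}\le\sum_{k\ge0}\prod_{j=1}^k36\Big(\frac Rj\Big)^{1/2}\max\Big(1,\frac Rj\Big)^{3/2}\le e^{3R/2}\sum_{k\ge0}\frac{(36\sqrt R)^k}{\sqrt{k!}}\le e^{CR}.
\end{equation}

\textbf{Step 5. Conclusion.}
Set $g_l=\chi g^0_l+(1-\chi)g^1_l$ for $l=0,1$. By \eqref{gi} and \eqref{chi}, condition \eqref{data} holds for all $R\ge1$ once $A_0$ is large. Let $V\in\mathcal B_I$ solve \eqref{fix} with these data. It solves \eqref{eqV} and is bounded by $\delta e^{-R}$. By Step 3 and uniqueness on subintervals, it equals $V^0$ on $[0,R/3]$ and $V^1$ on $[2R/3,R]$.
\end{proof}

\end{document}
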